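\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{nota*}{Notation}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remarks}
\numberwithin{equation}{prop}

\newcommand{\V}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\vp}{\varpi}
\newcommand{\ep}{\varepsilon}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\step}[2]{\medskip\noindent $#1^\circ$ {\it #2}\par}

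\begin{document}
\title{Overholonomicity of overconvergent $F$-isocrystals\\ over an arbitrary complete base field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that overconvergent $F$-isocrystals on smooth varieties are overholonomic over every complete nonarchimedean field of mixed characteristic, with no discreteness assumption on the valuation. This follows from a $p$-adic form of Bernstein's criterion: a module over the weakly completed Weyl algebra which is generated under Frobenius by a bounded set is holonomic as soon as its underlying topological vector space has minimal growth. The growth bound is optimal. The proof uses neither alterations, nor semistable reduction, nor the local monodromy theorem.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a complete nonarchimedean field of characteristic $0$ whose residue field $k$ has characteristic $p>0$. Berthelot's arithmetic $\mathcal D$-modules (see \cite{Be1}, \cite{Be2}, \cite{Be3}) are designed to embed the overconvergent $F$-isocrystals on $k$-varieties in a category on which the cohomological operations preserve finiteness.

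When the valuation is discrete and $k$ is perfect, this was achieved in three stages. First, Caro introduced overholonomic complexes, whose coherence survives inverse images, localizations and duals (see \cite{Ca1}). Next, Kedlaya proved the semistable reduction theorem from the $p$-adic local monodromy theorem and de Jong's alterations (see \cite{Ke2}). Finally, Caro and Tsuzuki deduced that overconvergent $F$-isocrystals on smooth varieties are overholonomic (see \cite{CT}). This strengthens Kedlaya's finiteness theorem for rigid cohomology \cite{Ke1}.

Caro then showed that holonomic $F$-modules on smooth projective formal schemes are overholonomic (see \cite{Ca2}). The theory has since been extended to imperfect residue fields by Caro \cite{Ca3}, and the theorem of \cite{CT} to varieties over Laurent series fields by Liu \cite{Liu}. In these works the valuation is discrete, which excludes for instance $K=\mathbb C_p$. Kedlaya has freed the local monodromy theorem from this hypothesis and has used it to give a new proof of semistable reduction (see \cite{Ke3}). We know of no earlier overholonomicity theorem for a non-discrete valuation.

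We work with modules over the weakly completed Weyl algebra $A_n$, which makes sense for every $K$. In the classical case, a theorem of Noot-Huyghe identifies its finitely presented modules with the coherent arithmetic $\mathcal D$-modules on $\A^n_k$ overconvergent at infinity (see \cite{Hu1}, \cite{Hu2}). The following statement is then the theorem of \cite{CT}, read on global sections. Like that theorem, it is local on the variety.

\begin{theoA}[see \ref{main} and \ref{nonsurj}]
Let $K$ be any complete nonarchimedean field of mixed characteristic with an isometric lifting of a power of Frobenius. Let $Y$ be a smooth affine $k$-variety with \'etale coordinates, $E$ an overconvergent $F$-isocrystal on $Y/K$, and $g:Y\to\A^{n'}_k$ any morphism, for example an immersion. Then $g_+E$ is overholonomic. More precisely, it has holonomic cohomology, and so does every complex obtained from such complexes by direct images, extraordinary inverse images, duals, localizations and tensor products.
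\end{theoA}

In particular, rigid cohomology of smooth varieties with these coefficients is finite dimensional over every such $K$. The key point is a criterion that assumes neither a finite rank nor coherence. To our knowledge it is new for discrete valuations as well.

\begin{theoB}[see \ref{criterion}]
Let $M$ be an $A_n$-module which is a countable union of Banach spaces on which $A_n$ acts boundedly, and which has a Frobenius structure. Then $M$ is finitely presented and holonomic if and only if
\begin{enumerate}
\item[(a)] $M$ is generated under Frobenius by a bounded set (a root, see \ref{defs}), and
\item[(b)] for each bounded set $B$ there is a bounded set $B'$ such that, for every integer $P\geq1$, $B$ lies modulo $p^PB'$ in a vector space of dimension $O(P^n)$.
\end{enumerate}
The exponent $n$ cannot be replaced by any larger real number.
\end{theoB}

For the sections of an overconvergent $F$-isocrystal, (b) only expresses that overconvergent functions are approximated geometrically by polynomials. Thus we follow the route taken by Bernstein in characteristic $0$ (see \cite{Bern}). His argument alone cannot suffice here, since it does not see Liouville exponents. It gives generators up to an error $p^P$, for each $P$ separately. We use Frobenius to compare different precisions $P$, and this allows us to sum the errors.

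Several tools are borrowed. Our roots are modelled on those of Lyubeznik's $F$-modules \cite{Ly}, and Frobenius descent was used to find generators in characteristic $p$ in \cite{ABL}. Our Bernstein inequality adapts Joseph's proof (see \cite[Ch.~9]{Co}, and \cite{Bav} for divided powers over a field). The flatness argument in \ref{flat} is that of Ardakov and Wadsley \cite[\S4]{AW}.

The growth condition is global. We therefore do not treat isocrystals which are overconvergent along only a part of the boundary, a case which \cite{CT} covers when the valuation is discrete.

The paper has two chapters. In the first, we state the finiteness theorem behind Theorem B, prove it after two preparatory estimates, and interpret it in terms of holonomicity. In the second, we apply it to the cohomological operations and to isocrystals. The last section deals with liftings of Frobenius which are not surjective.

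\begin{nota*}
We write $\V$ for the valuation ring of $K$ and $\mathfrak m$ for its maximal ideal. We write $\vp$ for $p$ seen as an element of $\V$, and normalize $|\vp|=p^{-1}$. For real $u$, $\vp^u$ means $\vp^{\lfloor u\rfloor}$. A product of $\V$-submodules is the $\V$-module generated by the products. We fix a power $q$ of $p$ and an isometric endomorphism $\sigma$ of $K$ lifting the $q$th power map of $k$. The pair $(q,\sigma)$ may always be replaced by a power. Until section \ref{lastsec}, $\sigma$ is assumed bijective. We use freely that completed tensor products over $K$ are exact on Banach spaces (see \cite{Gr}).
\end{nota*}

\section{A finiteness theorem for $F$-modules of minimal growth}

\subsection{Statement of the finiteness theorem}

\begin{empt}[The Weyl algebra]
Let $x=(x_1,\dots,x_n)$ and $\partial^{[\beta]}=\partial^\beta/\beta!$. For $s>0$, let $A(s)$ be the Banach algebra of the series $\Pi=\sum a_{\alpha\beta}x^\alpha\partial^{[\beta]}$ such that $|a_{\alpha\beta}|p^{s(|\alpha|+|\beta|)}\to0$. The maximum of these numbers is the norm $\|\Pi\|_s$, and $\cA(s)$ is the unit ball. We put $A=A_n=\bigcup_{s>0}A(s)$.

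Let $D_N$ be the $\V$-span of the $x^\alpha\partial^{[\beta]}$ with $|\alpha|+|\beta|\le N$. Then $D_ND_{N'}\subset D_{N+N'}$. For $s'<s$ we have
\begin{equation}\label{trunc}
D_N\subset\vp^{-sN}\cA(s),\qquad \cA(s)\subset(\cA(s)\cap D_N)+\vp^{(s-s')N}\cA(s'),
\end{equation}
the second inclusion by truncation in degree $N$. As $A_0=K$, we suppose $n\geq 1$ in this chapter.
\end{empt}

\begin{empt}[LB-modules]\label{LB}
An \emph{LB-space} is the union of an increasing sequence of $K$-Banach spaces with continuous inclusions, called its steps. A subset is \emph{bounded} if it is bounded in some step, and \emph{closed} if it meets each step in a closed set. A linear or semilinear map is \emph{bounded} if it preserves bounded sets. By Baire's theorem and the open mapping theorem, bounded sets lift to bounded sets along a bounded surjection of LB-spaces. We say that $X$ \emph{absorbs} $Y$ if $\vp^bY\subset X$ for some $b$.

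An \emph{LB-module} is an $A$-module $M$ which is an LB-space, such that $\cA(s)B$ is bounded for every $s$ and every bounded $B\subset M$.
\end{empt}

\begin{defi}\label{defs}
Let $M$ be an LB-module.
\begin{enumerate}
\item $M$ has \emph{dimension $\le d$} if, for every bounded $B$, there are a bounded $\V$-submodule $B'$ and $K$-subspaces $W_P$ ($P\geq1$) such that $B\subset W_P+\vp^PB'$ and $\dim W_P=O(P^d)$.
\item A \emph{Frobenius structure} is a bounded $\sigma$-semilinear map $\varphi:M\to M$ such that $\varphi x_i=x_i^q\varphi$ and $\partial_i\varphi=qx_i^{q-1}\varphi\partial_i$, and such that $(v_a)\mapsto\sum x^a\varphi(v_a)$ is a bijection $M^{q^n}\to M$. Here $a$ runs over $\{0,\dots,q-1\}^n$. For a $\V$-submodule $X$ we put $\Phi(X)=\bigoplus_a x^a\varphi(X)$.
\item A \emph{root} is a bounded $\V$-submodule $B$ such that each bounded set is absorbed by $\Phi^t(B)$ for all large $t$.
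\end{enumerate}
\end{defi}

\begin{theo}\label{fin}
An LB-module of dimension $\le n$ with a Frobenius structure and a root is finitely generated over $A$.
\end{theo}

\begin{rema}\label{sharp}
\begin{enumerate}
\item The bound $n$ is optimal. Fix $0<\theta<1$. Let $M_\ep$ be the Banach space of series $\sum a_\alpha x^\alpha$ with $|a_\alpha|p^{\ep|\alpha|^\theta}$ bounded, and let $M=\bigcup_{\ep>0}M_\ep$. The usual Frobenius makes the unit ball of $M_1$ a root, and truncation shows that $M$ has dimension $\le n/\theta$. Since $(i+j)^\theta\le i^\theta+j^\theta$ and $j^\theta=o(j)$, each $M_\ep$ is a proper $A$-submodule. So $M$ is not finitely generated.
\item The root is needed, as a countable direct sum of copies of $K\langle x\rangle^\dag$ shows.
\end{enumerate}
\end{rema}

\subsection{Frobenius descent and Bernstein's inequality}

We need Berthelot's Frobenius descent \cite{Be2} with an estimate which is uniform in the power of Frobenius.

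\begin{lemm}\label{descent}
Let $Q$ be a power of $p$ and let $s\le 1/(3n)$ be a positive rational number. For $\Pi\in A$ and $a,b\in\{0,\dots,Q-1\}^n$, define operators $\Pi_{ab}$ on $K\langle x\rangle^\dag$ by $\Pi(x^bf(x^Q))=\sum_ax^a(\Pi_{ab}f)(x^Q)$. Then $\theta_Q:\Pi\mapsto(\Pi_{ab})$ is a ring isomorphism $A(s/Q)\to\Mat_{Q^n}(A(s))$, and
$$p^{-1}\max\|\Pi_{ab}\|_s\le\|\Pi\|_{s/Q}\le p\max\|\Pi_{ab}\|_s .$$
\end{lemm}

\begin{proof}
By taking completed tensor products, it suffices to treat one variable with $p^{\pm3s}$ in place of $p^{\pm1}$. The kernel
$$\kappa(\Pi)=\sum_{j\geq0}\Pi(x^j)w^{-j-1}=\sum a_{\alpha\beta}x^\alpha(w-x)^{-\beta-1}$$
identifies $A(s)$ with the functions vanishing at $w=\infty$ on the bidisc $U_s=\{|x|\le p^s,\ |w-x|\geq p^{-s}\}\subset\A^1\times\mathbb P^1$. The supremum norm of $\kappa(\Pi)$ is $p^s\|\Pi\|_s$.

Put $(X,W)=(x^Q,w^Q)$. When $|x|,|w|\le p^{s/Q}$, we have $|W-X-(w-x)^Q|\le p^{s-1}<p^{-s}$. Hence $U_{s/Q}$ is the inverse image of $U_s$ under $(x,w)\mapsto(X,W)$. Consequently the functions on $U_{s/Q}$ vanishing at $w=\infty$ are, in a unique way, the sums
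$$f=\sum_{a,b<Q}x^aw^{Q-1-b}f_{ab}(X,W),$$
with $f_{ab}$ on $U_s$ vanishing at $W=\infty$. For $f=\kappa(\Pi)$, the expansion at infinity gives $f_{ab}=\kappa(\Pi_{ab})$. This proves bijectivity.

By the same inequality, the elements $x^a(w-x)^b$ ($a,b<Q$) are orthogonal over the functions on $U_s$ for the Gauss norm of $U_{s/Q}$. Their norms lie between $p^{-s}$ and $p^s$. The matrices passing between this basis and the basis $x^aw^b$ have entries in $\Z+\Z X$. Therefore $\|f\|/\max\|f_{ab}\|$ lies between $p^{-2s}$ and $p^{2s}$, and the estimate follows.
\end{proof}

\begin{empt}\label{morita}
If $M$ has a Frobenius structure and $Q=q^t$, then
\begin{equation}\label{matrix}
\Pi\cdot x^b\varphi^t(v)=\sum_ax^a\varphi^t\bigl(\sigma^{-t}(\Pi_{ab})v\bigr).
\end{equation}
Indeed this holds for $x_i$ and $\partial_i$, is multiplicative in $\Pi$, and extends by continuity. Thus a Frobenius structure is a bounded $A$-linear isomorphism $F^*M\to M$, where $F^*M$ is $M^{q^n}$ with $A$ acting through $\sigma^{-1}\theta_q$.
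\end{empt}

\begin{empt}[Length and rank]\label{length}
There is a length function $\ell$ on $\V$-modules, with values in $[0,\infty]$, such that $\ell(\V/a)=-\log_p|a|$. It is additive in exact sequences, and it is the supremum of its values on finitely generated submodules (see \cite{NR}). Define the \emph{rank} of a $\V$-module as the supremum of the minimal numbers of generators of its finitely generated submodules. As $\V$ is a valuation ring, $\V^d$ has rank $d$. The rank does not increase on subquotients and is additive on finite direct sums.

For $\V$-submodules $X,Y$ of a $K$-vector space, let $[X:Y]$ be the length and $r(X,Y)$ the rank of $(X+Y)/Y$. For an integer $L\geq0$ we have
\begin{equation}\label{lr}
L\,r(X,\vp^{-L}Y)\le[X:Y],\qquad\text{and}\qquad [X:Y]\le L\,r(X,Y)\ \text{ if }\ \vp^LX\subset Y.
\end{equation}
These inequalities reduce to finitely presented modules, where elementary divisors prove them.

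If $X\subset W+Y$ for a subspace $W$, then $r(X,Y)\le\dim W$. Conversely, if $[X:Y]<\infty$, there is a finite set $G\subset X$ with at most $r(X,Y)$ elements such that
\begin{equation}\label{almost}
\vp X\subset \V G+Y .
\end{equation}
To see this, take a finitely generated submodule of $(X+Y)/Y$ of colength $<1$.
\end{empt}

\begin{lemm}\label{bernstein}
Put $\gamma=((2n)!)^{-1/2}$. Let $Y$ be a $\V$-submodule of an $A$-module, and let $N\geq1$ be an integer. If $w\notin D_{5N}Y$, then $r(D_{3N}w,Y)\geq\gamma N^n$.
\end{lemm}

\begin{proof}
We first show that each coefficient $a_{\alpha\beta}$ of an operator $\Pi\in D_N$ lies in $D_{4N}\Pi D_{2N}$. The operation $\nabla_\mu\Pi=\sum_{\nu\le\mu}(-1)^{|\nu|}\partial^{[\mu-\nu]}\Pi\partial^{[\nu]}$ sends $x^\alpha\partial^{[\beta]}$ to $\binom\alpha\mu x^{\alpha-\mu}\partial^{[\beta]}$. The operation $\delta_i=[-,x_i]$ lowers $\beta_i$ by one. Hence
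$$\Pi_1:=\sum_\beta a_{\alpha\beta}\partial^{[\beta]}=\sum_{\mu\geq\alpha,\ |\mu|\le N}\binom\mu\alpha(-x)^{\mu-\alpha}\nabla_\mu\Pi,\qquad a_{\alpha\beta}=\sum_{|\beta+\mu|\le N}(-1)^{|\mu|}\partial^{[\mu]}\delta^{\beta+\mu}\Pi_1,$$
which gives the claim.

Let $d=r(D_{3N}w,Y)$, and choose $v_1,\dots,v_d\in D_{2N}w$ generating $D_{2N}w$ modulo $Y$. The map $\Pi\mapsto(\Pi v_i\bmod Y)_i$ sends $D_N$ to a quotient of $\V^{d^2}$, so it lifts to $\V^{d^2}$. If $d^2<\binom{N+2n}{2n}$, the kernel of the lifting contains an operator $\Pi$ with a unit coefficient. Then $\Pi D_{2N}w\subset D_NY$, and the claim gives $w\in D_{5N}Y$. So $d^2\geq\binom{N+2n}{2n}\geq\gamma^2N^{2n}$.
\end{proof}

\subsection{Proof of the finiteness theorem}

\begin{empt}
Let $M$ be as in \ref{fin}. After a normalization, the argument has five steps.
\end{empt}

\step{0}{Normalization.}
Put $s=1/(3n)$, $s_j=s/q^j$ and $\cA_j=\cA(s_j)$. Enlarging a root, we get a root $B_0$ which is stable under $\cA_0$. Let $B'$ be attached to $B_0$ by the dimension hypothesis. Replacing $\varphi$ by a power, and then by $\vp^{-b}\varphi$, we may assume $B_0+B'\subset\Phi(B_0)$.

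The modules $B_j=\cA_j\Phi^j(B_0)$ are then bounded and increasing, and they span $M$. By \ref{descent} and \eqref{matrix}, for $i\le j$ and $t\geq0$,
\begin{equation}\label{shift}
\vp\,\Phi^t(\cA_jB_i)\subset\cA_{j+t}B_{i+t}\subset\vp^{-1}\Phi^t(\cA_jB_i).
\end{equation}
The operation $\Phi$ commutes with sums, preserves and reflects inclusions, and multiplies lengths and ranks by $q^n$. Since $r(B_0,\vp^PB_1)=O(P^n)$, there is a constant $C_0$ such that
\begin{equation}\label{upper}
[B_j:\vp^PB_{j+1}]\le C_0\,q^{nj}P^{n+1}\qquad(j\geq0,\ P\geq1).
\end{equation}

\step{1}{For each integer $a\geq4$ there are $c,C$ such that, for all large integers $P$ and all $i\geq0$,}
\begin{equation}\label{onestep}
B_{i+1}\subset\vp^{-P}(\cA_{i+c}\cap D_{Cq^iP})B_i+\vp^{aP}B_{i+c}.
\end{equation}

Fix an integer $I$ and put $Y_i=\cA_{I+1}B_i+\vp^{(a+1)P}B_{I+1}$ for $i<I$. Suppose that some $w\in B_{i+1}$ is not in $\vp^{-P/2}Y_i$. Let $N=\lfloor P/(50s_I)\rfloor$, so that $D_{5N}\subset\vp^{-P/10}\cA_I$. For large $P$, lemma \ref{bernstein} gives $r(D_{3N}w,\vp^{-P/3}Y_i)\geq\gamma N^n$. Hence $r(\cA_IB_{i+1},\vp^{-P/5}Y_i)\geq\gamma N^n$, and by \eqref{lr}
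$$[\cA_IB_{i+1}:Y_i]\geq\gamma'q^{nI}P^{n+1},$$
where $\gamma'>0$ depends only on $n$. Filtering $B_I$ by the $\cA_IB_i$, we also have
$$\sum_{i<I}[\cA_IB_{i+1}:Y_i]\le[B_I:\vp^{(a+1)P}B_{I+1}]\le C_0(a+1)^{n+1}q^{nI}P^{n+1}.$$
Choose $I>C_0(a+1)^{n+1}/\gamma'$. Then for each large $P$ there is an $i<I$ with $B_{i+1}\subset\vp^{-P/2}Y_i$.

We move this inclusion to the index $0$ by \eqref{shift}, and from there to an arbitrary index $i$. This gives
$$B_{i+1}\subset\vp^{-P/2-4}\bigl(\cA_{i+I+1}B_i+\vp^{(a+1)P}B_{i+I+1}\bigr)\qquad(i\geq0).$$
Truncating the operators by \eqref{trunc}, we obtain \eqref{onestep} with $c=I+2$.

\step{2}{Put $X_N=D_NB_0$. With the same $a,c,C$, for all large integers $P$ and all $t\geq0$,}
\begin{equation}\label{manysteps}
B_t\subset\vp^{-((1+2/a)^t-1)P}\,X_{4Cq^tP}+\vp^PB_{t+c}.
\end{equation}

Define $u_0=P$ and $u_{j+1}=u_j+\lceil u_j/a\rceil$, so that $u_j\le(1+2/a)^jP$. Put $d_j=\sum_{h<j}Cq^{t-1-h}u_h$. We have
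$$B_t\subset\vp^{P-u_j}(\cA_{t+c}\cap D_{d_j})B_{t-j}+\vp^PB_{t+c}\qquad(0\le j\le t).$$
This follows by induction on $j$: apply \eqref{onestep} to $B_{t-j}$ with $\lceil u_j/a\rceil$ in place of $P$. Since $(1+2/a)/q\le3/4$, we have $d_t\le4Cq^tP$.

\step{3}{The multiplicity is almost attained along a geometric progression.}
Define
$$e=\inf_{\ep>0,\ l\geq0}\ \limsup_{N\to\infty}\ N^{-n}\,r(X_N,\vp^{\ep N}B_l).$$
It is finite because $X_N\subset\vp^{-sN}B_0$. We claim that for each $\delta>0$ there is an integer $N_*\geq 1$ such that, with $N_t=q^tN_*$,
\begin{equation}\label{lower}
\liminf_{t\to\infty}\ N_t^{-n}\,r(X_{N_t},\vp^{\ep N_t}B_l)\geq e-\delta\qquad\text{for all }\ep>0\text{ and all }l .
\end{equation}

We may assume $e>\delta$. Take the constants $c,C$ attached to $a=4$, and let $0<\eta<1$. Put $\ep_1=\min(s\eta/4,\eta/(8C))$, and choose $j\geq c$ with $s_j\le\ep_1/2$. By the definition of $e$ there is an integer $H$, as large as we like, with
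$$r(X_H,Y)\geq(e-\eta)H^n,\qquad Y:=\vp^{\ep_1H}B_j .$$
We fix such an $H$ and let $t$ vary. By \eqref{matrix}, $\Phi^t(X_H)$ is generated by elements $\Pi v$, where $v\in\Phi^t(B_0)\subset B_t$ and $\theta_{q^t}(\Pi)$ has its entries in $D_H$. By \ref{descent},
$$\|\Pi\|_{s_t}\le p^{sH+1},\qquad\|\Pi\|_{s_{t+j}}\le p^{\ep_1H/2+1}.$$
Let $\Pi'\in\vp^{-sH-1}D_{(1+\eta)q^tH}$ be the truncation of $\Pi$ in degree $(1+\eta)q^tH$. As $H$ is large,
$$\|\Pi-\Pi'\|_{s_{t+j}}\le p^{\,sH+1-(s-s_j)(1+\eta)H}\le p^{-2\ep_1H}.$$
Write $v=v'+v''$ according to \eqref{manysteps}, with $P=\lfloor2\ep_1H\rfloor$. Then $v'\in\vp^{-(3/2)^tP}X_{\eta q^tH}$ and $v''\in\vp^PB_{t+j}$. In particular $v'\in B_{t+j}$. In the decomposition
$$\Pi v=\Pi'v'+(\Pi-\Pi')v'+\Pi v'',$$
the last two terms therefore lie in $\vp^{\ep_1H+1}B_{t+j}\subset\Phi^t(Y)$.

Put $N_*=\lceil(1+2\eta)H\rceil$. We have shown that $\Phi^t(X_H)\subset\vp^{-L_t}X_{N_t}+\Phi^t(Y)$ for integers $L_t=O((3/2)^t)$. Thus
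$$r(X_{N_t},\vp^{L_t}\Phi^t(Y))\geq q^{nt}(e-\eta)H^n .$$
Now $L_t=o(N_t)$. So, for any given $\ep$ and $l$, we have $\vp^{\ep N_t}B_l\subset\vp^{L_t}\Phi^t(Y)$ when $t$ is large. Taking $\eta$ small and $H$ large gives \eqref{lower}.

\step{4}{Small vectors come from a fixed level.}
Fix $\delta>0$ with $\delta(2e+3)<\gamma\,6^{-n-1}$, and take $N_t$ as in \eqref{lower}. By the definition of $e$, there are $\ep_0$ and $l_0$ such that $r(X_N,\vp^{\ep_0N}B_{l_0})\le(e+\delta)N^n$ for all large $N$. Let $0<\ep\le\ep_0$, and let $l\geq l_0$ satisfy $s_l\le\delta\ep$. We claim that, for $N=N_t$ with $t$ large,
\begin{equation}\label{key}
X_{N/2}\cap\vp^{\ep N}B_l\ \subset\ \vp^{2\ep N/5}\cA_lB_{l_0}.
\end{equation}

Put $Y=\vp^{\ep N}B_l$ and $Y'=\vp^{\ep N}\cA_lB_{l_0}\subset Y$. We have $X_N\subset\vp^{-\delta\ep N}\cA_lB_0$ and $\vp^{\ep_0N}B_{l_0}\subset Y'$. We also have $r(X_N,\vp^{\delta\ep N}B_l)\geq(e-2\delta)N^n$ by \eqref{lower}. Hence \eqref{lr} gives, up to $O(N^n)$,
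$$[X_N:Y']\le(1+\delta)(e+\delta)\ep N^{n+1},\qquad[X_N:Y]\geq(1-\delta)(e-2\delta)\ep N^{n+1}.$$
Subtracting, we get
\begin{equation}\label{small}
[X_N\cap Y:Y']\le\delta(2e+3)\ep N^{n+1}+O(N^n).
\end{equation}

Suppose that $w\in X_{N/2}\cap Y$ is not in $\vp^{-\ep N/2}Y'$, and put $N'=\lfloor N/6\rfloor$. Since $\delta<1/6$, we have $D_{5N'}\vp^{-\ep N/3}Y'\subset\vp^{-\ep N/2}Y'$. So $r(D_{3N'}w,\vp^{-\ep N/3}Y')\geq\gamma N'^n$ by \ref{bernstein}. The module $Z=\vp^{\delta\ep N}D_{3N'}w$ is contained in $X_N\cap Y$, and by \eqref{lr}
$$[Z:Y']\geq\gamma\,6^{-n-1}\ep N^{n+1}-O(N^n).$$
For large $t$ this contradicts \eqref{small}. This proves \eqref{key}.

\step{5}{Conclusion.}
The integer $l_0$ being fixed, choose $a$ so large that $(1+2/a)^{l_0+1}-1\le1/(8q)$. By \eqref{manysteps}, there are $C'$ and $l$ such that for all large $P$ each $v\in B_{l_0+1}$ can be written
$$v=w(P)+z(P),\qquad w(P)\in\vp^{-P/(8q)}X_{C'P},\quad z(P)\in\vp^PB_l.$$
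Choose $\ep\le\ep_0$ with $2qC'\ep\le1$, and increase $l$ so that step $4^\circ$ applies. Put $w_t=w(\lfloor\ep N_t\rfloor)$. Then $w_t$ tends to $v$, and
$$w_{t+1}-w_t\in\vp^{-\ep N_t/8}X_{N_t/2}\cap\vp^{\ep N_t}B_l .$$
By \eqref{key}, $w_{t+1}-w_t\in\vp^{\ep N_t/4}\cA_lB_{l_0}$ for $t\geq t_0$, where $t_0$ does not depend on $v$.

Let $S$ be the set of sums $\sum_{j\geq0}\vp^ju_j$ with $u_j\in\cA_lB_{l_0}$. It is a bounded $\cA_l$-submodule of $M$. The formula $v=w_{t_0}+\sum_{t\geq t_0}(w_{t+1}-w_t)$ shows that $\vp^bB_{l_0+1}\subset S$ for some $b\geq 0$. By \eqref{upper} and \eqref{almost}, there is a finite set $G\subset B_{l_0}$ with
$$\vp B_{l_0}\subset\V G+\vp^{b+2}B_{l_0+1}\subset\V G+\vp^2S.$$
Hence $S\subset\vp^{-1}\cA_lG+\vp S$. As $\cA_l$ is complete and $S$ is bounded, iteration gives $S\subset\vp^{-1}\cA_lG$.

Therefore $AB_{l_0}=AB_{l_0+1}=AG$. Applying $\Phi^t$, we get $AB_{l_0+t}=AB_{l_0+t+1}$ for every $t$. The $B_j$ span $M$, so $M=AG$. \hfill$\Box$

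\subsection{Interpretation of the finiteness theorem in terms of holonomicity}

For discrete valuations, the foundations below are of a familiar kind (see \cite[\S3]{Be1}). We give proofs which are valid for every $K$.

\begin{lemm}\label{noeth}
Let $\V_0\subset\V$ be the ring of integers of a finite extension of $\Q_p$. Let $\mathcal R$ be a $\V_0$-algebra with a countable basis, such that $\bar R=k\otimes\mathcal R$ is left noetherian. Let $R$ be the completion of $K\otimes\mathcal R$ in which this basis is orthonormal, and $R^\circ$ its unit ball. Then every submodule $I\subset R^g$ is closed, and $I\cap(R^\circ)^g$ is finitely generated over $R^\circ$. Any family of basis vectors of $R^g$ which gives a basis of $\bar R^g/\bar I$ gives an orthonormal basis of $R^g/I$.
\end{lemm}

\begin{proof}
This is the usual proof for Tate algebras. Choose $f_1,\dots,f_h\in I$ of norm $1$ whose reductions generate $\bar I$. Among their products with the basis of $\mathcal R$, select a family reducing to a basis of $\bar I$, and add the given basis vectors. The coordinates of all these vectors lie in the closed subring of $\V$ generated by a null sequence. By \cite[2.3, Proposition 3 and Theorem 6]{Bo}, a family with this property which reduces to a basis is an orthonormal basis.

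An element of $I$ is thus the sum of some $\sum\Pi_if_i$, with $\|\Pi_i\|$ at most its norm, and of an element of $I$ in the closed span of the added vectors. The latter is zero, as one sees by rescaling it and reducing. All the assertions follow.
\end{proof}

\begin{empt}[Finite levels]\label{levels}
For radii $\rho_i>1$ in $p^\Q$ and levels $m_i\geq0$, put $\partial_i^{\langle b\rangle}=\lfloor b/p^{m_i}\rfloor!\,\partial_i^{[b]}$. Let $R$ be the Banach algebra with orthogonal basis $x^\alpha\partial^{\langle\beta\rangle}$, of norms $\rho^\alpha$. After a finite extension of $K$, choose scalars $c_i$, algebraic over $\Q_p$, with $|c_i|=\rho_i^{-1}$. Then \ref{noeth} applies to the basis $(cx)^\alpha\partial^{\langle\beta\rangle}$. The reduction is commutative:
$$\bar R=k[X_i,\xi_{i,0},\dots,\xi_{i,m_i}]_{1\le i\le n}\big/(\xi_{i,j}^p:\ j<m_i),$$
where $X_i$ and $\xi_{i,j}$ are the classes of $c_ix_i$ and $\partial_i^{[p^j]}$. This is a Gorenstein ring of dimension $2n$. Whenever we speak of reductions, we make such a finite extension. It does not affect the conclusions.

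Let $R_m$ be the algebra with all $\rho_i=p^{1/(m+1)}$ and all $m_i=m$. Then $A=\bigcup R_m$, with the same bounded sets. If $M=AG$ with $G$ finite, the Banach spaces $R_mG$ make $M$ an LB-module in which all submodules are closed. By \ref{LB}, every structure of LB-module on $M$ has these same bounded sets.
\end{empt}

\begin{prop}\label{flat}
The maps $R_m\to R_{m+1}$ are flat on both sides. Hence $A$ is coherent, and it is flat over each $R_m$.
\end{prop}

\begin{proof}
The transposition $x_i\mapsto x_i$, $\partial_i\mapsto-\partial_i$ exchanges the two sides. It is enough to treat $R\subset R'$ in the following two cases. In the first, one radius $\rho_i$ is lowered to $\tau>1$, and we put $\zeta=x_i$. In the second, one level $m_i$ is raised by $1$, and we put $\zeta=\partial_i^{[p^{m_i+1}]}$ and $\tau=1$. In both cases Leibniz's formula gives $\|[\zeta,\Pi]\|\le\tau\|\Pi\|$ for $\Pi\in R$.

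The closure in $R$ of $K[x_i]$ (resp.\ $K[\partial_i]$) is the algebra of a closed disc. Its closure in $R'$ is the algebra of the smaller disc $|\zeta|\le\tau$. Writing this variable on the left, we get an exact sequence of right $R$-modules
$$0\to R\langle T/\tau\rangle\xrightarrow{T-\zeta}R\langle T/\tau\rangle\to R'\to0 .$$
For a finitely generated left module $L$, we have $R\langle T/\tau\rangle\otimes_RL=L\langle T/\tau\rangle$, which is exact in $L$ by \ref{noeth}. So $\operatorname{Tor}_1^R(R',L)$ consists of the series $\sum v_jT^j$ with $\zeta v_0=0$, $\zeta v_{j+1}=v_j$ and $\|v_j\|\tau^j\to0$.

The $v_j$ generate a closed submodule, which is already generated by some $v_0,\dots,v_h$. Give it the equivalent quotient norm in which the generator $v_j$ has weight $\tau^{-j}$. Then $\zeta$ has operator norm $\le\tau$. So $\|v_j\|\le\tau^u\|v_{j+u}\|$ for all $u$, and $v_j=0$.
\end{proof}

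\begin{lemm}\label{dim}
For an $R_m$-module $L$ with a finite generating set $G$, let $\bar L$ be the reduction of $R_m^\circ G$.
\begin{enumerate}
\item If $\bar L$ has Krull dimension $\le d$, then $A\otimes_{R_m}L$ has dimension $\le d$.
\item Suppose that $M=AG$ has dimension $\le d$. Then, for large $m'$, the reduction of $R_{m'}G\subset M$ has Krull dimension $\le d$. If $M=A\otimes_{R_m}L$, the same holds for $R_{m'}\otimes_{R_m}L$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Choose a basis of $\bar L$ among the products of monomials with elements of $G$, by increasing degree. It has $O(N^d)$ members of degree $\le N$, and it lifts to an orthonormal basis of $L$. The norm in $R_{m+1}$ of a basis monomial of $R_m$ decreases exponentially with its degree. So the image $B$ of $R_m^\circ G$ satisfies the condition of \ref{defs}.1. By \eqref{trunc}, any $\cA(s)G$ lies in $\vp^{-O(P)}B+\vp^P\cA(s/2)G$, so it satisfies the condition too.

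(2) By \eqref{trunc}, there is an $m_1$ such that $D_NG\subset W_N+\vp R_{m_1}^\circ G$, with $W_N\subset R_{m_1}G$ of dimension $O(N^d)$. This inclusion persists in every $R_{m'}$-module which receives an $R_{m_1}$-linear map from $R_{m_1}G$. There it bounds the Hilbert function of the reduction. For large $m'$ both modules in the statement receive such a map, because $R_{m_1}G$ is finitely presented.
\end{proof}

\begin{defi}
An $A_n$-module is \emph{holonomic} if it is finitely generated and has dimension $\le n$.
\end{defi}

By the next proposition, this agrees with the usual homological definition.

\begin{prop}\label{hol}
\begin{enumerate}
\item Holonomic modules are stable under subquotients and extensions. They have finite length and are finitely presented.
\item A finitely presented module $M$ is holonomic if and only if $\Ext^i_A(M,A)=0$ for $i\ne n$. In that case the transpose $\DD M$ of $\Ext^n_A(M,A)$ is holonomic, and $\DD\DD M\cong M$.
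\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $M=AG$ be holonomic. There are $C$ and a bounded $B'$ with $r(D_NG,\vp^NB')\le CN^n$. Let $w_1,\dots,w_I$ satisfy $w_{i+1}\notin M_i:=\sum_{j\le i}Aw_j$ for $0\le i<I$. Choose $\ep<1$ so small that all $w_i$ lie in $A(3\ep)G$ and that $B=\cA(\ep/10)G$ absorbs $B'$.

Put $X=\sum D_{3N}w_i$. Truncation in degree $N$ gives $X\subset\vp^{-O(1)}D_{4N}G+\vp^{\ep N}B$. Hence $[X:\vp^{\ep N}B]\le2\ep N\,C(4N)^n$ for large $N$. On the other hand, $M_i$ is closed, so $w_{i+1}\notin D_{5N}(M_i+\vp^{3\ep N/5}B)$ for large $N$. By \ref{bernstein} and \eqref{lr},
$$[D_{3N}w_{i+1}:M_i+\vp^{\ep N}B]\geq\gamma\ep N^{n+1}/3 .$$
Summing, we get $I\le6\cdot4^nC/\gamma$. So $M$ has finite length.

By \ref{dim}, $M$ is a quotient of the finitely presented holonomic module $A\otimes_{R_m}R_mG$ for large $m$. That module has finite length, so $M$ is finitely presented.

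The dimension bound passes to quotients, and it passes to submodules by \eqref{almost}. Finally, let $B$ be a bounded $\V$-submodule of an extension of two holonomic modules, with submodule $M'$. Apply \eqref{almost} in the quotient. Modulo $\vp^PB'$, for a suitable bounded $B'$, and modulo the span of $O(P^n)$ elements of $B$, the set $\vp B$ lies in the fixed bounded subset $M'\cap(B+B')$ of $M'$. This proves stability under extensions.

(2) Write $M=A\otimes_{R_m}L$. By \ref{noeth}, the lattice of $L$ has a resolution by finite free $R_m^\circ$-modules, and it reduces to a resolution of $\bar L$. Hence the reduction of a lattice of $\Ext^i_{R_m}(L,R_m)$ is a subquotient of $\Ext^i_{\bar R_m}(\bar L,\bar R_m)$. The latter has Krull dimension $\le2n-i$, and it vanishes for $i<2n-\dim\bar L$. By \ref{flat} and \ref{dim}, $\Ext^i_A(M,A)$ has dimension $\le2n-i$, and it vanishes for $i<n$ when $M$ is holonomic.

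A module of dimension $\le n-1$ is zero. Indeed, let $w\neq0$, and let $B$ be bounded and stable under $\cA(1)$. Then \ref{bernstein} gives $r(D_{3N}w,\vp^{6N}B)\geq\gamma N^n$ for large $N$, while $D_{3N}w\subset\vp^{-3N}\cA(1)w$.

So $\Ext^i_A(-,A)$ vanishes for $i>n$ on all finitely presented modules, left or right. By this bound, the biduality isomorphism for $\mathrm{RHom}_A(-,A)$ extends from finite free modules to finitely presented ones. If $\Ext^i_A(M,A)=0$ for $i\neq n$, then $M\cong\Ext^n_A(\Ext^n_A(M,A),A)$, which has dimension $\le n$.
\end{proof}

\begin{theo}\label{criterion}
An LB-module with a Frobenius structure is holonomic if and only if it has a root and has dimension $\le n$.
\end{theo}

\begin{proof}
By \ref{fin}, it remains to see that a finitely generated module $M=AG$ with a Frobenius structure has a root. The set $\varphi(G)$ also generates $M$, so $\cA(s)\varphi(G)$ absorbs $G$ for all small $s$. By \ref{descent} and \eqref{matrix}, $\Phi(\cA(s)G)$ then absorbs $\cA(s/q)G$ for all small rational $s$. Hence $\cA(s)G$ is a root.
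\end{proof}

With \ref{hol} and \ref{sharp}, this proves Theorem B.

\section{Application to cohomological operations and overconvergent $F$-isocrystals}

By a \emph{holonomic $F$-module} we mean a holonomic module which admits a Frobenius structure.

\subsection{Restriction to a hyperplane and integration along a line}

In this section we write $x=x_n$ and $\partial=\partial_n$, and $x'$ denotes the other variables. For an LB-space $M$, let $M\langle y\rangle^\dag$ be the LB-space of series $\sum v_iy^i$ such that $v_i\in\vp^{\ep i}B$ for some $\ep>0$ and some bounded $B$. This functor is exact by \ref{LB}.

\begin{lemm}\label{loc}
If $M$ is a holonomic $F$-module, so is $M_x=M\langle y\rangle^\dag/(1-xy)M\langle y\rangle^\dag$.
\end{lemm}

\begin{proof}
We check the hypotheses of \ref{criterion}.

Define the ring $A_x$ like $A$, but allowing $\alpha_n\in\Z$ and reading $|\alpha|$ as $\sum|\alpha_i|$. A finite presentation of $M$ shows that $M_x=A_x\otimes_AM$. For $Q=p^{m+1}$, the $\Z_p$-span of the Laurent monomials with exponent $\alpha$ and coefficient $\vp^{\sum\lceil|\alpha_i|/Q\rceil}$ is a finitely generated algebra. It is stable under the $\partial_i^{[j]}$ for $j\le p^m$, because $\binom{u}{j}$ is divisible by $p$ when one of $u,u-1,\dots,u-j+1$ is divisible by $Q$. Together with these operators, it generates a ring whose graded ring for the order filtration is commutative and finitely generated. Lemma \ref{noeth} applies to its completion, and $A_x$ is the union of these completions. As in \ref{levels}, $M_x$ is therefore an LB-module.

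Let $G$ generate $M$. Every bounded subset of $M_x$ is absorbed by one of the bounded sets
$$B(\ep,s)=\Bigl\{\sum_{i\geq0}\vp^{\ep i}x^{-i}v_i:\ v_i\in\cA(s)G\Bigr\}.$$
We bring the first $N$ terms to the denominator $x^N$. For a suitable $N=O(P)$ this gives
$$B(\ep,s)\subset x^{-N}\vp^{-sN}\cA(s)G+\vp^PB(\ep/2,s).$$
There is an $s'\le s$, independent of $P$, such that $\cA(s)G\subset W+\vp^{P+(s+\ep)N+2}\cA(s')G$ with $\dim W=O(P^n)$. So $B(\ep,s)\subset x^{-N}W+\vp^PB(\ep/2,s')$, and $M_x$ has dimension $\le n$.

The module $M_x$ is also the cokernel of $1-x^qy$, and $x^q$ acts on $F^*M=M^{q^n}$ diagonally through $x$. Hence $(F^*M)_x=F^*(M_x)$, which gives a Frobenius structure. Finally, write $x^{-j}=x^{-qi}x^a$ with $0\le a<q$. The proof of \ref{criterion} then shows that $\Phi(B(\ep,s))$ absorbs $B(\ep/q,s/q)$ for small rational $s$. So $B(\ep,s)$ is a root.
\end{proof}

We now prove a form of the Berthelot--Kashiwara theorem. Call a vector $v$ \emph{evanescent} if there are $\ep>0$ and a bounded $B$ such that $x^iv\in\vp^{\ep i}B$ for all $i$.

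\begin{lemm}\label{kashiwara}
Let $L$ be a holonomic module whose elements are all evanescent. Then $xL=L$, and $L_0=\ker(x:L\to L)$ is a holonomic $A_{n-1}$-module.
\end{lemm}

\begin{proof}
The series $\varrho(v)=\sum_i\partial^{[i]}x^iv$ converges, by \eqref{trunc} with $s<\ep$. The relation $x\partial^{[i]}=\partial^{[i]}x-\partial^{[i-1]}$ gives $\varrho(v)\in L_0$. Moreover
$$v=\sum_j(-1)^j\partial^{[j]}\varrho(x^jv),$$
again with geometric convergence. For $u\in L_0$ we have $\partial^{[j]}u=-x\partial^{[j+1]}u$. Hence $xL=L$.

Truncate these series for the members of a generating set $G$, with an error in $\vp\cA(s)G$. The truncations still generate $L$, so $L$ is a quotient of some $(A/Ax)^g$. The elements of $A/Ax$ are evanescent, and the kernel is finitely generated by coherence. Repeating the argument, we get a presentation
$$(A/Ax)^h\to(A/Ax)^g\to L\to0.$$
Its matrix has entries in the kernel of $x$ on $A/Ax$, which is $A_{n-1}$. As $x$ is surjective on all the kernels and images, the snake lemma shows that the same matrix presents $L_0$.

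At a finite level, this presentation exhibits the model of $L$ as the completed tensor product of the model of $L_0$ with the closed span of the $\partial^{\langle j\rangle}$. Unless both are zero, the Krull dimensions of their reductions differ by $1$. We conclude by \ref{dim}.
\end{proof}

\begin{prop}\label{kercoker}
If $M$ is a holonomic $F$-module over $A_n$, the kernels and cokernels of $x$ and of $\partial$ on $M$ are holonomic $F$-modules over $A_{n-1}$.
\end{prop}

\begin{proof}
\emph{The operator $x$.} Let $T$ and $C$ be the kernel and the cokernel of $M\to M_x$. They are holonomic by \ref{loc} and \ref{hol}. Their elements are evanescent. Indeed, $v=(1-xy)\sum v_iy^i$ forces $v_i=x^iv$, and $x^N\sum x^{-i}v_i$ is congruent modulo $M$ to $\sum_{i>N}x^{N-i}v_i$. Since $xT=T$ and $x$ is bijective on $M_x$, we have
$$\ker(x|M)=\ker(x|T),\qquad M/xM\cong\ker(x|C).$$
These modules are holonomic by \ref{kashiwara}. The maps $x^{q-1}\varphi$ and $\varphi$ induce Frobenius structures on them respectively.

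\emph{Frobenius and the operator $\partial$.} For $0<a<q$, we have
$$\partial\,x^a\varphi(v)=x^{a-1}\varphi((a+qx\partial)v),\qquad\partial\varphi(v)=qx^{q-1}\varphi(\partial v).$$
The operator $a+qx\partial$ has the inverse $\sum_jc_jx^j\partial^{[j]}$ in $A$, where $c_j=(-q)^jj!/\prod_{i=0}^j(a+qi)$ satisfies $|c_j|\le|a|^{-1}p^{-j}$. Hence, for any module with a Frobenius structure, the kernel and cokernel of $\partial$ are isomorphic to their inverse images by Frobenius in the other variables.

\emph{Holonomicity for $\partial$.} This may be checked after a finite extension of $K$. So we assume that $K$ contains $\pi$ with $\pi^{p-1}=-p$ and, replacing $\sigma$ by a power, that $\sigma(\pi)=\pi$. The substitution $x\mapsto\partial/\pi$, $\partial\mapsto-\pi x$ is a bounded automorphism of $A$, since $1\le|j!/\pi^j|\le pj$ for $j\geq1$. This is the Fourier transform of \cite{Hu3}. Let $\widehat M$ be $M$ with the action twisted by this automorphism. It is holonomic. By the first case, it is enough to give it a Frobenius structure.

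Make $L=M\langle\xi\rangle^\dag$ an $A_{n+1}$-module, with the derivations in $x$ and $\xi$ acting as $\partial-\pi\xi$ and $\partial_\xi-\pi x$. Dwork's series $\exp(\pi(x\xi-x^q\xi^q))$ is an overconvergent unit. Its product with the natural Frobenius of $M\langle\xi\rangle^\dag$ is a Frobenius structure on $L$. By division by $\xi-\partial/\pi$, the map $\sum v_j\xi^j\mapsto\sum(\partial/\pi)^jv_j$ identifies $L/(\partial-\pi\xi)L$ with $M$. On this quotient $\xi$ acts as $\partial/\pi$, and its derivation acts as $-\pi x$. So the quotient is $\widehat M$, in the variables $(x',\xi)$. It has a Frobenius structure by the preceding paragraph.
\end{proof}

\subsection{Stability under cohomological operations}

\begin{empt}[The operations]\label{ops}
We use the classical formulas, and ignore shifts. The dual $\DD$ is the transpose of $\mathrm{RHom}_A(-,A)$. The external product is $M\boxtimes M'=A_{n+n'}\otimes^{\mathbb L}_{A_n\otimes A_{n'}}(M\otimes_KM')$. For the inclusion $i:\A^{n-1}\to\A^n$ of the hyperplane $x_n=0$ and the projection $\mathrm{pr}:\A^n\to\A^{n-1}$, we put
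$$i^!M=[M\xrightarrow{x_n}M],\quad \mathrm{pr}_+M=[M\xrightarrow{\partial_n}M],\quad i_+M=M\boxtimes A_1/A_1x,\quad\mathrm{pr}^!M=M\boxtimes A_1/A_1\partial.$$

A morphism $g:\A^n_\V\to\A^{n'}_\V$ is the composite of $x\mapsto(x,0)$, of the automorphism $\tau:(x,y)\mapsto(x,y+g(x))$, and of a projection. By Taylor's formula, $\tau^{\pm1}$ sends $D_N$ into $D_{CN}$ for some constant $C$. So $\tau$ induces a bounded automorphism of $A_{n+n'}$, by which we transport modules. This defines $g_+$ and $g^!$.

The tensor product is $\Delta^!(M\boxtimes M')$, where $\Delta$ is the diagonal. Localization along $f\in\V[x]$ is the tensor product with $K\langle x,1/f\rangle^\dag$.
\end{empt}

\begin{defi}
Following Caro \cite{Ca1}, we call a complex of $A_n$-modules \emph{overholonomic} if it has bounded holonomic cohomology, and keeps this property after any finite sequence of duals, localizations and functors $g_+$, $g^!$. We let $\cC_n$ be the triangulated subcategory of $D^{\mathrm b}(A_n)$ generated by the holonomic $F$-modules.
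\end{defi}

\begin{theo}\label{stab}
The objects of $\cC_n$ have holonomic cohomology. The categories $\cC_n$ are stable under $\DD$, $\boxtimes$, $g_+$, $g^!$ and tensor products.
\end{theo}

\begin{proof}
The first assertion follows from \ref{hol}.1. For the second, it is enough to apply each functor to holonomic $F$-modules. The functors $i^!$ and $\mathrm{pr}_+$ are covered by \ref{kercoker}.

The dual is holonomic by \ref{hol}.2. Let $a^*=(q-1-a_i)_i$, and denote transposition by $\Pi\mapsto{}^{\mathrm t}\Pi$. Then $({}^{\mathrm t}\Pi)_{ab}={}^{\mathrm t}(\Pi_{b^*a^*})$, as one checks on $x_i$ and $\partial_i$. So $\DD$ commutes with the Morita equivalence $F^*$ of \ref{morita}.

For $M\boxtimes M'$, choose models $L,L'$ at the same large level, and resolve them by finite free modules. The completed tensor product of the resolutions resolves $L\hot L'$, whose reduction is $\bar L\otimes_k\bar L'$. By \ref{flat} and \ref{dim}, $M\boxtimes M'$ is a holonomic module. It has a Frobenius structure, because $\theta_q$ is compatible with tensor products. The modules $A_1/A_1\partial=K\langle x\rangle^\dag$ and $A_1/A_1x=K\langle x,1/x\rangle^\dag/K\langle x\rangle^\dag$ are holonomic $F$-modules. This settles $\mathrm{pr}^!$ and $i_+$.

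Transport by $\tau$ preserves holonomicity. It turns $\varphi$ into a Frobenius structure $\varphi'$ relative to another lifting, which sends each coordinate $z_i$ to $z_i^q-h_i$ with $h_i\in\mathfrak m[z]$. The Taylor isomorphism between the two inverse images converges by \eqref{trunc}, since the $h_i$ have Gauss norm $<1$. It provides the Frobenius structure $v\mapsto\sum_\beta h^\beta\varphi'(\partial^{[\beta]}v)$ for the standard lifting. The other functors are composites of those already treated.
\end{proof}

\subsection{Overholonomicity of overconvergent $F$-isocrystals}

\begin{empt}\label{isoc}
Let $Y$ be an affine $k$-variety with an \'etale morphism $x:Y\to\A^n_k$. Every smooth variety is covered by such open sets. Lift $Y$ to an \'etale $\V[x]$-algebra $\V[z]/I$, where the $x_i$ are among the variables $z_j$, and put $O_Y=K\langle z\rangle^\dag/I$.

We use the Monsky--Washnitzer description of isocrystals, which does not require a discrete valuation (see \cite[Ch.~4 and 8]{LS}). An overconvergent isocrystal $E$ on $Y/K$ is a finite projective $O_Y$-module $M=\Gamma(E)$ with an integrable connection which satisfies the following condition. Choose generators $e_1,\dots,e_r$ of $M$, and let $M(\rho)$ be the image of $K\langle z/\rho\rangle^r$. This is a Banach space, since it maps continuously and injectively to the completion of $M$. Then, for each $s>0$ and all $\rho>1$ close enough to $1$, the operators $\partial^{[\beta]}$ have norm $O(p^{s|\beta|})$ on $M(\rho)$. Thus $M=\bigcup M(\rho)$ is an LB-module over $A_n$. Its de Rham complex computes $H^*_{\mathrm{rig}}(Y/K,E)$.

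By \'etaleness, the $\sigma$-semilinear lifting $x_i\mapsto x_i^q$ extends to a lifting $\varphi$ of Frobenius on $O_Y$, and the $x^a$ form a basis of $O_Y$ over $\varphi(O_Y)$. So a Frobenius structure on $E$ gives one on $M$ in the sense of \ref{defs}.
\end{empt}

\begin{prop}\label{isochol}
If $E$ is an overconvergent $F$-isocrystal on $Y/K$, then $\Gamma(E)$ is a holonomic $F$-module over $A_n$.
\end{prop}

\begin{proof}
Let $B(\rho)$ be the image in $M$ of the unit ball of $K\langle z/\rho\rangle^r$. Modulo $\vp^PB(\rho^{1/2})$, it lies in the span of the $z^\alpha e_i$ with $|\alpha|=O(P)$. This span has dimension $O(P^n)$, because $K[z]/I$ has Krull dimension $\le n$. So $M$ has dimension $\le n$.

Represent $\varphi(z_j)$ by $z_j^q+h_j$, where $h_j\in K\langle z\rangle^\dag$ has Gauss norm $<1$. For $\rho$ close to $1$, consider the map
$$\bigoplus_{0\le b_j<q}K\langle z/\rho\rangle\to K\langle z/\rho^{1/q}\rangle,\qquad(u_b)\mapsto\sum z^b\,u_b^\sigma(z^q+h).$$
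It differs from a bijective isometry by a map of norm $<1$, so it is bijective. Each of the finitely many vectors $z^be_i$ can be written $\sum_ax^a\varphi(v_a)$, and the $v_a$ lie in $M(\rho)$ for $\rho$ close to $1$. It follows that $\Phi(B(\rho))$ absorbs $B(\rho^{1/q})$ for all $\rho$ close to $1$. Hence $B(\rho)$ is a root, and \ref{criterion} applies.
\end{proof}

\begin{empt}
Let $g:Y\to\A^{n'}_k$ be a morphism, and lift its coordinates to $g_j\in\V[z]/I$. We define $g_+E$ through the graph, as usual. For $J\subset\{1,\dots,n'\}$, let $U_J\subset Y\times\A^{n'}$ be the open set where $y_j\ne g_j$ for all $j\in J$. It is affine and \'etale over $\A^{n+n'}$. The modules of sections of the inverse images of $E$ on the $U_J$ form a \v Cech complex of $A_{n+n'}$-modules, the local cohomology along the graph. Up to a shift, $g_+E$ is its direct image under the projection $\A^{n+n'}\to\A^{n'}$.
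\end{empt}

\begin{theo}\label{main}
Every object of $\cC_n$ is overholonomic, and $\cC_n$ is stable under localization. For every overconvergent $F$-isocrystal $E$ on $Y/K$ and every $g:Y\to\A_k^{n'}$, the complex $g_+E$ belongs to $\cC_{n'}$.
\end{theo}

\begin{proof}
By \ref{isochol}, the module $K\langle x,1/f\rangle^\dag$ belongs to $\cC_n$. So \ref{stab} gives the first sentence. The terms of the \v Cech complex are holonomic $F$-modules, again by \ref{isochol}. Its direct image lies in $\cC_{n'}$ by \ref{stab}.
\end{proof}

\begin{coro}\label{rig}
For every smooth $k$-variety $Y$ and every overconvergent $F$-isocrystal $E$ on $Y/K$, the spaces $H^i_{\mathrm{rig}}(Y/K,E)$ are finite dimensional.
\end{coro}

\begin{proof}
The spectral sequence of a finite open covering reduces us to the situation of \ref{isoc}. The de Rham complex is then the direct image of $\Gamma(E)$ to $\A^0$, so it lies in $\cC_0$.
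\end{proof}

We also obtain finiteness for Berthelot's sheaves. For any $K$, the sections of $\mathcal D^\dag_{\Q}$ on an affine formal open set $\mathfrak U$ with coordinates are the series $\sum a_\beta\partial^{[\beta]}$, with $a_\beta\in\mathcal O(\mathfrak U_K)$ and $\|a_\beta\|=O(\eta^{|\beta|})$ for some $\eta<1$.

\begin{coro}\label{sheaf}
Let $T$ be any divisor of $\mathbb P^n_k$, and $E$ an overconvergent $F$-isocrystal on its complement. Then $\mathrm{sp}_*E$ is locally of finite presentation over $\mathcal D^\dag_{\widehat{\mathbb P}^n,\Q}$.
\end{coro}

\begin{proof}
Take a standard chart $\A^n$, put $Y=\A^n_k\setminus T$, and choose a finite presentation of $M=\Gamma(E|_Y)$ over $A$. For an affine open set $\mathfrak U\subset\widehat\A^n$, consider the functor sending an LB-module $L$ to the quotient of $\mathcal O(\mathfrak U_K)\hot_KL$ by the images of the $x_i\otimes1-1\otimes x_i$. The completed tensor product is taken on each step. This functor is right exact by \ref{LB}. It sends $A$ to $\Gamma(\mathfrak U,\mathcal D^\dag_\Q)$. It sends $O_Y$ to $\Gamma(\mathfrak U,\mathcal O({}^\dag T)_\Q)$, and hence the projective $O_Y$-module $M$ to $\Gamma(\mathfrak U,\mathrm{sp}_*E)$.
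\end{proof}

\subsection{Some complements for non-surjective liftings of Frobenius}\label{lastsec}

We now drop the assumption that $\sigma$ is bijective, so that $k$ may be imperfect. Let $K'$ be the completion of $\varinjlim(K\xrightarrow{\sigma}K\xrightarrow{\sigma}\cdots)$, on which $\sigma$ is an automorphism. A holonomic module $M$ over $K$ will be called an $F$-module if $M_{K'}=M\hot_KK'$ has a Frobenius structure.

\begin{theo}\label{nonsurj}
The statements \ref{stab}, \ref{isochol}, \ref{main}, \ref{rig} and \ref{sheaf} hold over $K$.
\end{theo}

\begin{proof}
The results \ref{noeth}--\ref{hol} and \ref{kashiwara} do not involve Frobenius. In this chapter, Frobenius served only to prove the finite generation of $M_x$ and of $\Gamma(E)$. These are LB-modules of dimension $\le n$ over $K$, and their formation commutes with $\hot K'$. So do the operations of \ref{ops} and their holonomic cohomology modules, by exactness. It is therefore enough to show that an LB-module $L$ is finitely generated when $L_{K'}$ is.

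Let $G'$ generate $L_{K'}$. Approximate its elements by elements of $L\otimes_KK'$, with an error in $\vp\cA(s)_{K'}G'$. The approximations still generate, so $L_{K'}$ is generated by finitely many $g_i\in L$. Write $v\in L$ as $\sum\Pi_ig_i$ with $\Pi_i\in A_{K'}$. The coefficients of the $\Pi_i$ lie, together with $1$, in a closed $K$-subspace of $K'$ of countable type. Such a subspace carries a bounded $K$-linear form $\lambda$ with $\lambda(1)=1$. Applying $\lambda$, we get $v=\sum\lambda(\Pi_i)g_i$.
\end{proof}

This completes the proof of Theorem A.

\begin{thebibliography}{Bern}
\small
\bibitem[ABL]{ABL} J.~\`Alvarez Montaner, M.~Blickle, G.~Lyubeznik, \emph{Generators of $D$-modules in positive characteristic}, Math. Res. Lett. 12 (2005).
\bibitem[AW]{AW} K.~Ardakov, S.~Wadsley, \emph{$\widehat{\mathcal D}$-modules on rigid analytic spaces I}, J. reine angew. Math. 747 (2019).
\bibitem[Bav]{Bav} V.~V.~Bavula, \emph{Dimension, multiplicity, holonomic modules, and an analogue of the inequality of Bernstein for rings of differential operators in prime characteristic}, Represent. Theory 13 (2009).
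\bibitem[Bern]{Bern} I.~N.~Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).
\bibitem[Be1]{Be1} P.~Berthelot, \emph{$\mathcal D$-modules arithm\'etiques I. Op\'erateurs diff\'erentiels de niveau fini}, Ann. Sci. \'Ec. Norm. Sup. 29 (1996).
\bibitem[Be2]{Be2} P.~Berthelot, \emph{$\mathcal D$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).
\bibitem[Be3]{Be3} P.~Berthelot, \emph{Introduction \`a la th\'eorie arithm\'etique des $\mathcal D$-modules}, Ast\'erisque 279 (2002).
\bibitem[Bo]{Bo} S.~Bosch, \emph{Lectures on formal and rigid geometry}, Lecture Notes in Math. 2105, Springer, 2014.
\bibitem[Ca1]{Ca1} D.~Caro, \emph{$\mathcal D$-modules arithm\'etiques surholonomes}, Ann. Sci. \'Ec. Norm. Sup. 42 (2009).
\bibitem[Ca2]{Ca2} D.~Caro, \emph{Stabilit\'e de l'holonomie sur les vari\'et\'es quasi-projectives}, Compos. Math. 147 (2011).
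\bibitem[Ca3]{Ca3} D.~Caro, \emph{Arithmetic $\mathcal D$-modules over algebraic varieties of characteristic $p>0$}, arXiv:1909.08432.
\bibitem[CT]{CT} D.~Caro, N.~Tsuzuki, \emph{Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. 176 (2012); arXiv:0803.2105.
\bibitem[Co]{Co} S.~C.~Coutinho, \emph{A primer of algebraic $D$-modules}, Cambridge Univ. Press, 1995.
\bibitem[Gr]{Gr} L.~Gruson, \emph{Th\'eorie de Fredholm $p$-adique}, Bull. Soc. Math. France 94 (1966).
\bibitem[Hu1]{Hu1} C.~Huyghe, \emph{$\mathcal D^\dag(\infty)$-affinit\'e des sch\'emas projectifs}, Ann. Inst. Fourier 48 (1998).
\bibitem[Hu2]{Hu2} C.~Noot-Huyghe, \emph{Un th\'eor\`eme de comparaison entre les faisceaux d'op\'erateurs diff\'erentiels de Berthelot et de Mebkhout--Narv\'aez-Macarro}, J. Algebraic Geom. 12 (2003).
\bibitem[Hu3]{Hu3} C.~Noot-Huyghe, \emph{Transformation de Fourier des $\mathcal D$-modules arithm\'etiques I}, in Geometric aspects of Dwork theory, de Gruyter, 2004.
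\bibitem[Ke1]{Ke1} K.~S.~Kedlaya, \emph{Finiteness of rigid cohomology with coefficients}, Duke Math. J. 134 (2006).
\bibitem[Ke2]{Ke2} K.~S.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, IV}, Compos. Math. 147 (2011).
\bibitem[Ke3]{Ke3} K.~S.~Kedlaya, \emph{Monodromy representations of $p$-adic differential equations in families}, arXiv:2209.00593.
\bibitem[LS]{LS} B.~Le Stum, \emph{Rigid cohomology}, Cambridge Tracts in Math. 172, 2007.
\bibitem[Liu]{Liu} Y.~Liu, \emph{Overholonomicity of overconvergent $F$-isocrystals over Laurent series fields}, arXiv:2611.08193.
\bibitem[Ly]{Ly} G.~Lyubeznik, \emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$}, J. reine angew. Math. 491 (1997).
\bibitem[NR]{NR} D.~G.~Northcott, M.~Reufel, \emph{A generalization of the concept of length}, Quart. J. Math. 16 (1965).
\end{thebibliography}

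\end{document}
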